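# Sharp front asymptotics for non-cooperative Fisher–KPP systems in periodic media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Fisher–KPP systems with mutation and competition, with any number of components, in space-time periodic media of any dimension $d$. These systems have no comparison principle. For every nonzero compactly supported initial datum we prove that the invasion front has the logarithmic delay $\frac{d+2}{2}\log t$, uniformly in all directions, and we find the exact asymptotics of its leading edge. Under a vector form of the original KPP condition, we prove that the critical pulsating front exists, is unique, and attracts the solution with a convergent shift. This convergence is new even for a single equation when $d\ge2$. An example shows that it can fail without an additional condition.

## 1. Introduction

### 1.1 Setting

Alfaro and Griette [AG] constructed a pulsating front for the system

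$$\partial_tu_i=\partial_{xx}u_i+u_i\big(r_i(x)-\gamma_i(x)(u_1+u_2)\big)+\mu(x)(u_{3-i}-u_i),\qquad i=1,2,\tag{1}$$

with smooth periodic coefficients and $\gamma_i,\mu>0$. The underlying question is whether such fronts describe actual invasions. We address it for the general system

$$\mathcal Lu=-\mathcal N(t,x,u),\qquad(\mathcal Lu)_i=\partial_tu_i-A_i:\nabla^2u_i-b_i\cdot\nabla u_i-\sum_{j=1}^Nl_{ij}u_j,\tag{2}$$

where $x\in\mathbb R^d$ and $u\in[0,\infty)^N$. All coefficients are smooth and $\mathbb Z^{1+d}$-periodic in $(t,x)$. We assume throughout:

**(H1)** Each $A_i$ is symmetric positive definite, $l_{ij}\ge0$ for $i\ne j$, and the matrix $(\max_{t,x}l_{ij})$ is irreducible.

**(H2)** $\mathcal N_i=g_i(t,x,u)u_i$, with $g_i$ smooth, $g_i\ge0$ and $g_i(t,x,0)=0$. Nonnegative solutions with bounded initial data remain bounded.

Hypothesis (H2) holds for Lotka–Volterra competition $g_i=\sum_jc_{ij}u_j$ with $c_{ij}>0$ [G2], and so for (1).

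For $\xi\in\mathbb R^d$, let $k(\xi)$ be the principal eigenvalue defined by

$$\mathcal L\big(e^{k(\xi)t-\xi\cdot x}\varphi_\xi\big)=0,\qquad\mathcal L^*\big(e^{\xi\cdot x-k(\xi)t}\psi_\xi\big)=0,$$

with $\varphi_\xi,\psi_\xi$ positive and periodic. We normalize so that $\sum_i\varphi_{\xi,i}$ has mean one and $\int_{[0,1]^d}\varphi_\xi\cdot\psi_\xi\,dx=1$. The last standing assumption is that zero is unstable:

**(H3)** $k(0)>0$.

By Lemma 6 below, $k$ is smooth and superlinear, with positive definite Hessian. Its Legendre transform $I(v)=\sup_\xi(\xi\cdot v-k(\xi))$ is therefore smooth, and $\nabla I=(\nabla k)^{-1}$.

For a unit vector $\nu$, the critical speed $c_\nu=\min_{\lambda>0}k(\lambda\nu)/\lambda$ is attained at a unique $\lambda_\nu$. Put

$$\xi_\nu=\lambda_\nu\nu,\qquad\ell_\nu(t,x)=\lambda_\nu(x\cdot\nu-c_\nu t).$$

The function $\xi\cdot\nabla k(\xi)-k(\xi)=I(\nabla k(\xi))$ has positive radial derivative away from $0$, and it vanishes exactly at the points $\xi_\nu$. Finally, set

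$$\kappa=\frac{d+2}2,\qquad z(t,x)=tI(x/t)+\kappa\log t,\qquad\nu(t,x)=\frac{\nabla I(x/t)}{|\nabla I(x/t)|},\qquad P(z)=(1+z_+)e^{-z_+}.$$

Where $\nabla I(x/t)=0$, choose $\nu(t,x)$ arbitrarily.

### 1.2 Previous results

**Non-cooperative systems.** After [AG, GR], travelling waves and spreading speeds were obtained by Girardin [G1] for constant coefficients, and by Griette and Matano [GM] for two species in a periodic line.

For (2) with Lotka–Volterra competition, Girardin [G2] proved the Freidlin–Gärtner formula. It locates the front up to $o(t)$, and he mentions the logarithmic delay as a further problem. Girardin and Nadin [GN] excluded fronts slower than $c_\nu$ and constructed waves with rational direction and rational speed $c\ge c_\nu$. They conjectured that fully periodic profiles exist in general.

Also without a comparison principle, Bouin, Henderson and Ryzhik [BHR] located the front up to $O(1)$ for two nonlocal models. Avery and Scheel [AS] proved front selection for open sets of data under spectral hypotheses. These works concern one-dimensional, translation-invariant problems.

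**Scalar equations.** For constant coefficients, the sharp asymptotics are due to Bramson [B] when $d=1$. When $d\ge2$ they are due to Gärtner [Ga] and to Roquejoffre, Rossi and Roussier-Michon [RRR].

In spatially periodic media, pulsating fronts are unique [HR]. For $d=1$, Hamel, Nolen, Roquejoffre and Ryzhik [HNRR] proved the delay and convergence up to a bounded shift. Lubetzky, Thornett and Zeitouni [LTZ] obtained the limit for the equation of branching Brownian motion. For $d\ge2$, the best result I know is Shabani's [S], which locates the front of $u_t=\Delta u+\mu(x)f(u)$ up to $O(1)$ along each ray. See [HW] for recent partial results on lattices.

### 1.3 New results

In the following statements, $u$ solves (2) with a continuous, compactly supported initial datum $u_0\ge0$, $u_0\not\equiv0$. The first theorem needs only (H1)–(H3).

**Theorem 1 (position and leading edge).** *There are $\delta,c,C>0$ and a continuous function $a:\mathbb S^{d-1}\to(0,\infty)$, depending on $u_0$, such that the following hold for every $i$.*

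*(i) For large $t$,*
$$cP(z)\le u_i(t,x)\le CP(z)\quad\text{where }z\le\delta t,\qquad u_i(t,x)\le Ce^{-ct}\quad\text{where }z\ge\delta t.$$

*(ii) With $\nu=\nu(t,x)$, uniformly as $z\to+\infty$ and $z/t\to0$,*
$$u_i(t,x)=\big(a(\nu)+o(1)\big)\,ze^{-z}\varphi_{\xi_\nu,i}(t,x).$$

Formula (17) below gives $a$. To identify the whole profile we use one more condition.

**(A$_\nu$)** There are $p\ge2$ and $\varepsilon_0>0$ such that, with $\varphi=\varphi_{\xi_\nu}$ and $\psi=\psi_{\xi_\nu}$,
$$\sum_i\rho_i\,\psi_i\varphi_i^{1-p}\,|w_i|^{p-2}w_i\,\big(\mathcal N_i(t,x,U)-\mathcal N_i(t,x,\tilde U)\big)\ge0,\qquad w=U-\tilde U,$$
for all $(t,x)$, all $U,\tilde U\in[0,\infty)^N$ and all $\rho_i\in[1-\varepsilon_0,1+\varepsilon_0]$.

For one equation with reaction $f$, this is the original KPP condition $f_u(t,x,u)\le f_u(t,x,0)$. For systems it does not imply a comparison principle.

A *critical front* in direction $\nu$ is a bounded, nonnegative, nonzero solution of (2) on $\mathbb R^{1+d}$ that tends to $0$ uniformly as $\ell_\nu\to+\infty$. We require no periodicity, monotonicity, decay rate, or limit behind the front.

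**Theorem 2 (uniqueness and convergence).** *Let $S$ be a compact set of directions in which (A$_\nu$) holds. There is a continuous profile $\mathcal U_\nu(s,t,x)$, $\nu\in S$, which is periodic in $(t,x)$, satisfies $cP(s)\le\mathcal U_{\nu,i}\le CP(s)$, and has the following properties.*

*(i) The critical fronts in direction $\nu$ are exactly the pulsating fronts $\mathcal U_\nu(\ell_\nu(t,x)+s_0,t,x)$, $s_0\in\mathbb R$.*

*(ii) For every $M$, with $\nu=\nu(t,x)$,*
$$u(t,x)-\mathcal U_\nu\Big(tI(x/t)+\frac{d+2}2\log t-\log a(\nu),\,t,\,x\Big)\longrightarrow0\qquad(t\to\infty),\tag{3}$$
*uniformly on $\{x:z\ge-M,\ \nu(t,x)\in S\}$.*

Part (i) proves the critical-speed case of the conjecture of [GN] under (A$_\nu$).

To read (3) along a ray, suppose $I(0)<0$. Let $\sigma$ be a unit vector, let $w>0$ solve $I(w\sigma)=0$, and let $\nu$ be the direction of $\nabla I(w\sigma)$. Then the front on the ray $\mathbb R_+\sigma$ is at distance
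$$wt-\frac{d+2}{2\lambda_\nu\,\nu\cdot\sigma}\log t+\frac{\log a(\nu)}{\lambda_\nu\,\nu\cdot\sigma}+o(1).$$

**Corollary 3.** *If $N=1$ and $g$ is strictly increasing in $u$, then (3) holds uniformly on $\mathbb R^d$.*

**Corollary 4.** *Consider (1) with $k(0)>0$, and let $c^*,\lambda^*$ be the rightward critical speed and decay rate. Assume one of the following:*

- *(a) $|r_1-r_2|\le\frac32\mu$, with $\gamma_1,\gamma_2$ arbitrary;*
- *(b) $(r_1-r_2)/\mu$ is constant and $\frac18<\gamma_1/\gamma_2<8$;*
- *(c) the coefficients are constant and $(r_1-r_2)(\gamma_1-\gamma_2)\ge0$.*

*Then the pulsating front $U$ of speed $c^*$ is unique up to time translation. Moreover, there is $t_0$ such that, for every $M$,*
$$u(t,x)-U\Big(t-\frac3{2c^*\lambda^*}\log t+t_0,\,x\Big)\to0\quad\text{uniformly for }x\ge c^*t-\frac3{2\lambda^*}\log t-M.$$

The front of [AG] has speed at most $c^*$, hence exactly $c^*$ by [GN], so it is this front. Case (c) contains the trade-off model of [GR], for every mutation rate.

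**Proposition 5.** *There is a constant-coefficient system with $N=3$ and $d=1$, satisfying (H1)–(H3), for which (3) fails for every continuous periodic profile.*

Thus the position of the front is universal, while convergence of its profile is not. For (1), Theorem 1 covers all coefficients with $k(0)>0$. I do not know whether (3) does.

**Method.** We build explicit curved barriers that treat all directions at once. A reflection identity then determines the amplitude, and an entropy estimate replaces the sliding method. The viewpoint of an absorbing boundary and of matching at the diffusive scale comes from [HNRR, NRR]. The moment in Section 4 is an analogue of the derivative martingale [LS]. The entropy is of the type used in [MMP].

Vector inequalities are componentwise. We use the comparison principle only for linear cooperative operators of the form $\mathcal L$ plus a bounded diagonal term.

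## 2. The Green matrix

Let $G(t,x;s,y)$ be the Green matrix of $\mathcal L$. Given $\xi$, put $\Sigma=\nabla^2k(\xi)$, let $\Gamma_\tau$ be the centred Gaussian density with covariance $\tau\Sigma$, and set
$$\beta_\tau(Z)=\tau^{-d/2}e^{-|Z|/\sqrt\tau}.$$

**Lemma 6.** *The functions $k,\varphi_\xi,\psi_\xi$ are smooth in $\xi$, $k$ is superlinear, and $\nabla^2k>0$. With $\tau=t-s>0$ and $Z=x-y-\tau\nabla k(\xi)$,*
$$G_{ij}(t,x;s,y)=e^{k(\xi)\tau-\xi\cdot(x-y)}\varphi_{\xi,i}(t,x)\psi_{\xi,j}(s,y)\Big[\Gamma_\tau(Z)+O\big((1+\tau)^{-1/2}\beta_\tau(Z)\big)\Big],\tag{4}$$
*uniformly for $\xi$ in compact sets.*

*Proof.* We use the classical spectral method for local limit theorems. The matrix $G$ is nonnegative and has Gaussian upper bounds for bounded $\tau$. This gives the required estimate when $\tau\le N$. For $\tau\ge N$, all entries of $G$ are positive, by (H1) and the strong maximum principle.

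For $\zeta=\xi+\mathrm i\theta$, define
$$G^\zeta(t,x;s,y)=\sum_{\mathbf j\in\mathbb Z^d}e^{\zeta\cdot(x-y-\mathbf j)}G(t,x;s,y+\mathbf j).$$
This is the Green matrix of $e^{\zeta\cdot x}\mathcal Le^{-\zeta\cdot x}$ on the torus. Its period map is compact and analytic in $\zeta$. For real $\zeta$, the $N$th power of that map is strongly positive, so by Krein–Rutman $e^{k(\xi)}$ is a simple, strictly dominant eigenvalue. Analytic perturbation gives smoothness and, for $|\theta|\le\theta_0$ and $\tau\ge N$,
$$G^\zeta=e^{k(\zeta)\tau}\big[\varphi_\zeta(t,x)\psi_\zeta(s,y)^T+O(e^{-c\tau})\big].$$

Take $\tau=N$ and $x,y\in[0,1]^d$. Keeping one suitable term of the sum gives $G^\xi_{ij}\ge c_Re^{R|\xi|}$ for every $R$. Hence $k$ is superlinear.

For bounded $\xi$, the terms indexed by $0$ and by the coordinate vectors are bounded below. Therefore $|G^{\xi+\mathrm i\theta}_{ij}|\le e^{-c|\theta|^2}G^\xi_{ij}$ for $\theta\in[-\pi,\pi]^d$. Iterating,
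$$|G^{\xi+\mathrm i\theta}|\le Ce^{(k(\xi)-c|\theta|^2)\tau}\qquad(\tau\ge N).$$
In particular $\operatorname{Re}k(\xi+\mathrm i\theta)\le k(\xi)-c|\theta|^2$ for small $\theta$, so $\Sigma>0$.

Insert these estimates and the Taylor expansion of $k$ into
$$e^{\xi\cdot(x-y)}G=(2\pi)^{-d}\int_{[-\pi,\pi]^d}e^{-\mathrm i\theta\cdot(x-y)}G^{\xi+\mathrm i\theta}\,d\theta.$$
We obtain (4) with its error replaced by
$$C\int(|\theta|+\tau|\theta|^3)e^{-c\tau|\theta|^2}d\theta+Ce^{-c\tau}=O(\tau^{-(d+1)/2}).$$

To gain the spatial decay, apply this weaker estimate at $\xi+\eta$, where $|\eta|=\tau^{-1/2}$ and $\eta\cdot Z=|Z|/\sqrt\tau$. By Taylor expansion in $\eta$, the bracket in (4) equals
$$e^{-\eta\cdot Z+\tau\eta\cdot\Sigma\eta/2}\big[\Gamma_\tau(Z-\tau\Sigma\eta)+O(\tau^{-(d+1)/2})\big].$$
The main term is exactly $\Gamma_\tau(Z)$, and the error is $O(\tau^{-1/2}\beta_\tau(Z))$. ∎

If $(x-y)/\tau$ stays bounded, the choice $\xi=\nabla I((x-y)/\tau)$ gives, for $\tau\ge1$,
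$$G_{ij}=\frac{e^{-\tau I((x-y)/\tau)}}{\sqrt{(2\pi\tau)^d\det\Sigma}}\,\varphi_{\xi,i}(t,x)\psi_{\xi,j}(s,y)\big(1+O(\tau^{-1/2})\big).\tag{5}$$

## 3. Curved barriers and the position of the front

In this section $\xi=\nabla I(x/t)$ varies with the point. Put
$$J=(\nabla^2k(\xi))^{-1},\qquad D=\tfrac12\xi\cdot\nabla^2k(\xi)\xi,\qquad I=I(x/t).$$
Then
$$\nabla z=\xi,\qquad\partial_tz=-k(\xi)+\kappa/t,\qquad\nabla\xi=J/t,\qquad\partial_t\xi=-J\nabla k(\xi)/t.\tag{6}$$

We work in
$$\Omega_T=\{t\ge T,\ z_0\le z\le t\},$$
with $z_0\ge1$ and $T$ large. Since $\min I=-k(0)<0$, the vector $\xi$ stays in a compact subset of $\mathbb R^d\setminus\{0\}$ there. So $D$ is bounded above and below by positive constants.

Primes denote derivatives of $\lambda\mapsto F(\lambda\xi)$ at $\lambda=1$. For a smooth function $\alpha$ on $\mathbb R^d\setminus\{0\}$, let $\Phi=\alpha(\xi)\varphi_\xi(t,x)$. For $f=f(t,z)$, define
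$$W_\alpha[f]=e^{-z}\Big\{f\Big(\Phi-\frac1{2t}J:\nabla_\xi^2\Phi\Big)-f_z\Phi'+\frac12f_{zz}\Phi''\Big\}.$$

**Lemma 7.** *In $\Omega_T$ we have $e^z\mathcal LW_\alpha[f]=(\mathcal Hf)\Phi+O_\alpha(\mathcal E[f])$, where*
$$\mathcal Hf=f_t+\frac{zf_z-f}t-Df_{zz},$$
$$\mathcal E[f]=\frac{|f|}{t^2}+\frac{|f_t|}t+\frac{\log t}t\big(|f_z|+z|f_{zz}|\big)+|f_{tz}|+|f_{tzz}|+|f_{zzz}|+|f_{zzzz}|.$$

*Proof.* For frozen $\xi$, let $\mathcal L_\xi=e^{\xi\cdot x-k(\xi)t}\mathcal Le^{k(\xi)t-\xi\cdot x}$. On the $i$th component,
$$\nabla_\xi\mathcal L_\xi=\nabla k+2A_i(\nabla-\xi)+b_i,\qquad\nabla_\xi^2\mathcal L_\xi=\nabla^2k-2A_i.$$
Let $\Theta(t,x,\xi)$ be smooth and periodic in $(t,x)$, and let $F=F(t,z)$. The chain rule, (6), and the identity $\kappa-\frac12J:\nabla^2k=1$ give
$$\begin{aligned}e^z\mathcal L(e^{-z}F\Theta)={}&F\Big(\mathcal L_\xi\Theta-\frac{\Theta+\mathcal Q\Theta}t\Big)+F_t\Theta+F_z(I-\mathcal L_\xi')\Theta\\&+F_{zz}\big(\tfrac12\mathcal L_\xi''-D\big)\Theta+O\Big(\frac{|F|}{t^2}+\frac{|F_z|}t\Big),\end{aligned}$$
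where
$$\mathcal Q\Theta=\sum_{a,b}J_{ab}\Big((\partial_{\xi_a}\mathcal L_\xi)\partial_{\xi_b}\Theta+\tfrac12(\partial_{\xi_a}\partial_{\xi_b}\mathcal L_\xi)\Theta\Big).$$
Differentiating $\mathcal L_\xi\Phi=0$ in $\xi$ gives
$$\mathcal Q\Phi=-\tfrac12\mathcal L_\xi(J:\nabla^2_\xi\Phi),\qquad\mathcal L_\xi'\Phi+\mathcal L_\xi\Phi'=0,\qquad\mathcal L_\xi''\Phi+2\mathcal L_\xi'\Phi'+\mathcal L_\xi\Phi''=0.$$
Apply the chain-rule formula to the four terms of $W_\alpha[f]$ and use these identities. Up to $O(\mathcal E[f])$, what remains is
$$(f_t-f/t+If_z-Df_{zz})\Phi-If_{zz}\Phi'.$$
Since $I=(z-\kappa\log t)/t$, the lemma follows. ∎

Set
$$\omega=z^{-3/2}+zt^{-5/4},\qquad F_T=T^{1/4}\sqrt z+T^{1/2}\frac{z^2}t+Kz\big(2-(T/t)^{1/4}\big),$$
and write $V_T=W_1[F_T]$ and $W_\alpha=W_\alpha[z]$.

**Lemma 8.** *One can fix $K\ge1$, $z_0$ and $T_0$ so that, for $T\ge T_0$, the following hold in $\Omega_T$ with constants independent of $T$:*
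$$\tfrac12F_Te^{-z}\varphi_\xi\le V_T\le2F_Te^{-z}\varphi_\xi,\qquad\mathcal LV_T\ge cT^{1/4}\omega e^{-z},\tag{7}$$
$$W_\alpha=e^{-z}\big(\alpha z\varphi_\xi+O_\alpha(1)\big),\qquad|\mathcal LW_\alpha|\le C_\alpha\omega e^{-z}.\tag{8}$$

*Proof.* Direct computation gives
$$\mathcal HF_T=T^{1/4}\Big(\frac D4z^{-3/2}+\frac K4zt^{-5/4}-\frac{\sqrt z}{2t}-\frac{2DT^{1/4}}t\Big).$$
The negative terms are controlled by
$$\frac{\sqrt z}t=(z^{-3/2})^{1/5}(zt^{-5/4})^{4/5},\qquad\frac{T^{1/4}}t\le t^{-3/4}=(z^{-3/2})^{2/5}(zt^{-5/4})^{3/5}.$$
By Young's inequality, $\mathcal HF_T\ge cT^{1/4}\omega$ for large $K$. The last identity also shows that $\omega\ge t^{-3/4}$. Hence
$$\mathcal E[F_T]\le C\Big(T^{1/4}z^{-5/2}+T^{1/4}\frac{\log t}t+T^{1/2}\frac{z\log t}{t^2}\Big)\le CT^{1/4}\omega\big(z^{-1}+t^{-1/4}\log t\big).$$
Also $|\partial_zF_T|+|\partial_z^2F_T|\le CF_T/z$. Taking $z_0$ and $T_0$ large proves (7). For (8), use $\mathcal Hz=0$ and $\mathcal E[z]\le Ct^{-1}\log t\le C\omega$. ∎

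### Proof of Theorem 1(i)

**Upper bound.** The solution lies below the linear solution with datum $u_0$. On $z=t$, (4) therefore gives
$$u\le Ct^{-d/2}e^{-tI}=Cte^{-z}.$$
Since $u$ is bounded, a multiple of $V_{T_0}$ dominates $u$ on the whole parabolic boundary of $\Omega_{T_0}$. Comparison gives $u\le CP(z)$ for $z\le t$. Consequently,
$$0\le g_i(t,x,u)\le Cze^{-z},\qquad|\mathcal Lu|\le C\omega e^{-z}\qquad\text{in }\Omega_{T_0}.\tag{9}$$

If $z\ge\delta t$ and $t$ is large, then $x/t$ is at distance at least $c_\delta$ from the convex body $\{I\le0\}$. Let $\nu$ be the outer normal at the nearest point. Then $u\le Ce^{-\ell_\nu}\le Ce^{-ct}$.

**Lower bound at the leading edge.** Let $\underline V=W_1-V_T/(8K)$, and fix $T$ large. By (7)–(9), $\underline V\le0$ on $z=z_0$ and on $z=t$, and in $\Omega_T$
$$(\mathcal L\underline V)_i+g_i(t,x,u(t,x))\underline V_i\le(C-cT^{1/4})\omega e^{-z}\le0.$$
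The function $u$ solves the corresponding linear cooperative system, and $u(T,\cdot)$ is positive. Hence $u\ge\varepsilon\underline V$ in $\Omega_T$ for some $\varepsilon>0$. Moreover,
$$\underline V\ge\Big(z-C-\frac{F_T}{4K}\Big)e^{-z}\varphi_\xi\ge\frac z4e^{-z}\varphi_\xi\qquad\text{for }z_1\le z\le\delta t,$$
if $z_1$ is large and $\delta$ is small.

**Lower bound behind the front.** We first claim that if $t_n\to\infty$ and one component of $u(t_n,x_n)$ tends to $0$, then all do. Along a subsequence, lattice translates of $u$ converge to a bounded nonnegative entire solution with one component vanishing at some point $(t_*,x_*)$. By (H1) and the strong maximum principle, this solution vanishes identically at time $t_*-N$, and hence at time $t_*$. This proves the claim.

Thus, for $t\ge T_1$, we have $g_i\le k(0)/2$ wherever $u_i$ is sufficiently small. Choose $\varepsilon$ small, with $u>\varepsilon\varphi_0$ on the parabolic boundary of $\{t\ge T_1,\ z\le z_1\}$. This region has compact time sections. At a first contact point, where $u_i=\varepsilon\varphi_{0,i}$, we would have
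$$0\ge\big(\mathcal L(u-\varepsilon\varphi_0)\big)_i=(k(0)-g_i)u_i>0.$$
So $u\ge\varepsilon\varphi_0$ throughout the region. ∎

## 4. The amplitude of the leading edge

### 4.1 A reflection formula

Fix $\nu$. From now on $\xi=\xi_\nu$, $v=\nabla k(\xi)$ and $\ell=\ell_\nu$, and $\Sigma,D,\varphi,\psi$ are evaluated at $\xi$. Constants in this section are uniform in $\nu$.

To points $(t,x)$ and $(r,y)$ we attach the moving coordinates $X=x-tv$ and $Y=y-rv$. Then $\ell(t,x)=\xi\cdot X$. For any bounded nonnegative solution $u$, put
$$h_i=e^\ell u_i/\varphi_i,\qquad m=e^\ell\psi\cdot u,\qquad n=e^\ell\psi\cdot\mathcal N(u).$$
Duhamel's formula and (4) give
$$h_i(t,x)+\int_s^t\!\!\int\tilde\Gamma_{t-r}\,n(r,y)\,dy\,dr=\int\tilde\Gamma_{t-s}\,m(s,y)\,dy.\tag{10}$$
Here each $\tilde\Gamma_\tau$ is nonnegative and equals $\Gamma_\tau(X-Y)+O((1+\tau)^{-1/2}\beta_\tau(X-Y))$.

Let $X^*=X-(\xi\cdot X)\Sigma\xi/D$. This reflection reverses the sign of $\ell$ and preserves $\Gamma_\tau$. Define
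$$Q_s(t,X)=\int\big[\Gamma_{t-s}(X-Y)-\Gamma_{t-s}(X-Y^*)\big]m(s,y)\,dy,$$
$$\tilde\beta_\tau=(1+\tau)^{-1/2}\big(\beta_\tau(X-Y)+\beta_\tau(X^*-Y)\big).$$
We have
$$|\Gamma_\tau(X-Y)-\Gamma_\tau(X-Y^*)|\le C(1+|\xi\cdot Y|)\tilde\beta_\tau.$$
This follows from the mean value theorem if $1+|\xi\cdot Y|\le\sqrt\tau$, and from $\Gamma_\tau\le C\beta_\tau$ otherwise.

Subtract (10) at $X^*$ from (10) at $X$. Since $u$ is bounded, $h_i\le Ce^{-\ell(t,x)}$ at the reflected point. We get
$$|h_i(t,x)-Q_s(t,X)|\le Ce^{-\ell(t,x)}+C\!\int\!\tilde\beta_{t-s}\,m(s,y)\,dy+C\!\int_s^t\!\!\int\!\tilde\beta_{t-r}(1+|\xi\cdot Y|)\,n\,dy\,dr.\tag{11}$$
We will also use the elementary bound
$$\int\beta_\tau(X-Y)e^{-|\xi\cdot Y-b|/4}\,dY\le C(1+\tau)^{-1/2}\qquad(b\in\mathbb R).\tag{12}$$

### 4.2 The diffusive scale

Return to the solution with compactly supported datum.

**Lemma 9.** *There is a continuous $a>0$ such that the asymptotics in Theorem 1(ii) hold uniformly on $\sqrt t/M\le z\le M\sqrt t$, for every fixed $M$.*

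*Proof.* **Step 1: bounds on $m$ and $n$.** We claim that, for large $r$ and all $y$,
$$m\le Cr^{-(d+1)/2}e^{-|Y|/(2\sqrt r)},\qquad n\le Cr^{-\kappa}e^{-|\ell+\kappa\log r|/2-|Y|/(4\sqrt r)}.\tag{13}$$

For $|Y|\le r^{2/3}$, Taylor expansion of $I$ at $v$ gives
$$z=\ell+\kappa\log r+q,\qquad q=\frac{Y\cdot\Sigma^{-1}Y}{2r}+O\Big(\frac{|Y|^3}{r^2}\Big)\ge\frac{c|Y|^2}r.\tag{14}$$
Thus $e^\ell=r^{-\kappa}e^{z-q}$. Theorem 1(i) and $|\mathcal N(u)|\le C|u|^2$ yield
$$m\le Cr^{-\kappa}e^{-q}(1+z_+),\qquad n\le Cr^{-\kappa}e^{-q-|z|/2}.$$
These imply (13), because $z_+\le C(\log r+|Y|+q)$ and $|z|\ge|\ell+\kappa\log r|-q$.

For $|Y|\ge r^{2/3}$, comparison with the linear solution and (4) give $n\le Cm\le Ce^{-|Y|/\sqrt r}$. Also $|u|\le C\min(1,e^{-\ell})$, so $n\le Ce^{-|\ell|}$. Take the geometric mean of the two bounds for $n$. Since $|Y|/\sqrt r\ge r^{1/6}$, (13) follows.

Integrating (13) gives
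$$\int m\,dy\le Cr^{-1/2},\qquad\int|Y|^2m\,dy\le Cr^{1/2},\qquad\int(1+|\ell|)n\,dy\le Cr^{-3/2}\log r.\tag{15}$$

**Step 2: a convergent moment.** Differentiating the adjoint exponential solutions radially in $\xi$ shows that $\Psi=e^\ell(\ell\psi+\psi')$ solves $\mathcal L^*\Psi=0$. By (15),
$$\Big|\frac d{dr}\int\Psi\cdot u\,dy\Big|=\Big|\int\Psi\cdot\mathcal N(u)\,dy\Big|\le Cr^{-3/2}\log r.$$
Moreover $\int\Psi\cdot u=\int\ell m+O(r^{-1/2})$. Hence the limit
$$\mathcal M(\nu)=\lim_{r\to\infty}\int\ell(r,y)\,m(r,y)\,dy\tag{16}$$
exists uniformly in $\nu$, and it is continuous. Define
$$a(\nu)=\frac{\mathcal M(\nu)}{D\sqrt{(2\pi)^d\det\Sigma}}.\tag{17}$$

**Step 3: reflection.** Let $\sqrt t/M\le z\le M\sqrt t$ and $\nu=\nu(t,x)$. Then $I(x/t)=O(t^{-1/2})$, so $\nabla I(x/t)=\xi_\nu+O(t^{-1/2})$. It follows that $|X|=O(\sqrt t)$ and $\ell=z+O(\log t)$.

Use (11) with $s=\sqrt t$. Its first error term is exponentially small in $\sqrt t$. By (15), the second term and the part $r\le t/2$ of the third are $O(t^{-(d+1)/2}s^{-1/2}\log s)$. By (12) and (13), the remaining part is at most
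$$Ct^{-\kappa}\log t\int_{t/2}^t\frac{dr}{1+t-r}\le Ct^{-\kappa}\log^2t.$$
All three terms are therefore $o(t^{-(d+1)/2})$.

Since $Y-Y^*=(\xi\cdot Y)\Sigma\xi/D$, Taylor's formula gives
$$Q_s(t,X)=\frac{(\xi\cdot X)\Gamma_{t-s}(X)}{D(t-s)}\int(\ell m)(s,y)\,dy+O\Big(t^{-\kappa}\int|Y|^2m(s,y)\,dy\Big).$$
Using (15) and (16), we conclude that
$$h_i(t,x)=\frac{\mathcal M(\nu)\,\ell\,\Gamma_t(X)}{Dt}+o(t^{-(d+1)/2}).$$
By (14), this is the claimed asymptotic formula. Theorem 1(i) forces $a>0$. ∎

### 4.3 Proof of Theorem 1(ii)

Given $\eta>0$, choose a smooth $\alpha$, homogeneous of degree zero, with $|\alpha-a|\le\eta$ on the unit sphere. We claim that, for large $T$,
$$|u_i-W_{\alpha,i}|\le4\eta V_{T,i}\qquad\text{in }\Omega_T.\tag{18}$$

We first check this on the parabolic boundary. Everywhere in $\Omega_T$,
$$|u-W_\alpha|\le C_\alpha ze^{-z},\qquad F_T/z\ge1+(\sqrt T/z)^{1/2}+\sqrt T\,z/t.$$
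Fix $M$ large and then take $T$ large. These bounds give (18) on $z=z_0$, on $z=t$, and on the part of $t=T$ outside $\sqrt T/M\le z\le M\sqrt T$. Lemma 9 gives it on the remaining part of $t=T$.

In the interior, (7)–(9) give $|(\mathcal L(u-W_\alpha))_i|\le4\eta(\mathcal LV_T)_i$ for large $T$. Comparison proves (18).

Now keep $T$ fixed and let $z\to\infty$ with $z/t\to0$. Then $F_T/z\to2K$ and $\nabla I(x/t)-\xi_{\nu(t,x)}\to0$. Hence
$$\limsup\Big|\frac{u_i}{ze^{-z}\varphi_{\xi_\nu,i}}-a(\nu)\Big|\le(16K+1)\eta.$$
The constant $K$ does not depend on $\eta$, so the proof is complete. ∎

## 5. Critical fronts

We keep the notation of §4.1.

### 5.1 Every critical front has an amplitude

The next lemma does not use (A$_\nu$).

**Lemma 10.** *For every critical front $U$ there is $B\ge0$ such that $U_i=(B+o(1))\ell e^{-\ell}\varphi_i$ for all $i$, uniformly as $\ell\to+\infty$.*

*Proof.* **Step 1: exponential decay.** Put $\hat v=\nabla k(\frac34\xi)$ and $\delta_0=\xi\cdot(v-\hat v)>0$. Since $k(\frac34\xi)>\frac34k(\xi)$, we have $-I(\hat v)>\frac34\delta_0$. By (5), we can fix $\tau$ so large that
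$$\int_{|x-y_0-\tau\hat v|<1}G_{ij}(s+\tau,x;s,y)\,dx\ge2e^{3\delta_0\tau/4}\qquad\text{whenever }|y-y_0|<1.$$

Let $\hat G$ be the Green matrix of $\mathcal L+\operatorname{diag}g(t,x,U)$. By Duhamel's formula,
$$0\le G-\hat G\le\iint G\operatorname{diag}(g)\,G.$$
For our fixed $\tau$ and bounded $x-y$, the right side tends to $0$ uniformly as $\ell(s,y)\to+\infty$. Hence the local mass $\mathfrak m(s,y_0)=\sum_i\int_{|y-y_0|<1}U_i(s,y)\,dy$ satisfies
$$\mathfrak m(s+\tau,y_0+\tau\hat v)\ge e^{3\delta_0\tau/4}\,\mathfrak m(s,y_0)$$
whenever $\ell(s,y_0)$ is large.

Each such step lowers $\ell$ by $\delta_0\tau$, and $\mathfrak m$ is bounded. Iteration gives $\mathfrak m\le Ce^{-3\ell/4}$. Comparison with the linear flow over one unit of time then gives $U\le Ce^{-3\ell/4}$. Therefore $n\le Ce^{-|\ell|/2}$.

**Step 2: linear growth on average.** Apply (10) at a point with $\ell=0$, taking $t-s=\rho^2$ large. By (12), the left side is at most $C\rho$. On the right, $\tilde\Gamma\ge c\rho^{-d}$ for $|X-Y|\le\rho$. So the mean of $m(s,\cdot)$ over any ball of radius $\rho\ge1$ centred on $\{\ell=0\}$ is at most $C\rho$. Summing over concentric balls,
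$$\int\beta_\tau(X-Y)m(s,y)\,dy\le C\sqrt\tau\qquad(\tau\ge1,\ |\xi\cdot X|\le\sqrt\tau).\tag{19}$$

**Step 3: the limit.** Let $\tau=t-s\ge2$ and $0\le\ell\le\sqrt\tau$. By (11), (12) and (19),
$$h_i(t,x)=Q_s(t,X)+O(\log\tau).$$
By (19) again, $|\nabla_X^2Q_s|\le C\tau^{-1/2}$ and $|\partial_t\nabla_XQ_s|\le C\tau^{-1}$. Since $Q_s$ vanishes on $\ell=0$, the quotient $Q_s/\ell$ has $X$-gradient $O(\tau^{-1/2})$ and time derivative $O(\tau^{-1})$.

Consider two points $(t,X)$ and $(\bar t,\bar X)$ with
$$\rho\le\ell,\bar\ell\le\rho^2,\qquad|X-\bar X|+|t-\bar t|^{1/2}\le\rho^2,$$
where $\rho$ is large. Taking $s=\min(t,\bar t)-\rho^6$, we obtain
$$\big|h_i(t,x)/\ell-h_j(\bar t,\bar x)/\bar\ell\big|\le C\rho^{-1}\log\rho.\tag{20}$$

Now take any two points with $\ell,\bar\ell\ge\rho$. Move each repeatedly in direction $\nu$, doubling its value of $\ell$ at each step. The errors in (20) sum to $O(\rho^{-1}\log\rho)$. After sufficiently many steps, (20) also compares the two moved points directly. So (20) holds for all such pairs, with a larger $C$. The Cauchy criterion gives $B$. ∎

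### 5.2 The amplitude determines the front

**Lemma 11.** *Assume (A$_\nu$). Two critical fronts with the same amplitude $B$ coincide, and $B=0$ does not occur.*

*Proof.* Let $U,\tilde U$ be the two fronts. If $B=0$, take $\tilde U=0$ instead. Put
$$w=U-\tilde U,\qquad E=e^{-\ell}\varphi,\qquad h_i=w_i/E_i.$$
Then $|h|\le Ce^\ell$ everywhere, and $h=o(\ell)$ as $\ell\to+\infty$. We must show that $h=0$.

**Step 1: $h$ is bounded.** Let
$$E^\sharp=e^{-\ell}(\ell\varphi-\varphi'),\qquad E^\flat=E-e^{-3\ell/2}\varphi_{3\xi/2}.$$
Then $\mathcal LE^\sharp=0$, and $\mathcal LE^\flat\ge ce^{-3\ell/2}$ because $k(\frac32\xi)>\frac32k(\xi)$. Fix $L$ so that $E^\sharp\ge\ell E/2$ and $E^\flat\ge E/2$ for $\ell\ge L$.

We have $|\mathcal Lw|\le Ce^{-3\ell/2}$. So there is $C_0$ such that, for every $\varepsilon>0$, the functions
$$y_\pm=C_0E^\flat+\varepsilon E^\sharp\pm w$$
are supersolutions in $\ell\ge L$. They are nonnegative on $\ell=L$ and for $\ell\ge L_\varepsilon$.

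In the slab $L\le\ell\le L_\varepsilon$ they are bounded, and $e^{-bt}E^\flat$ is a positive supersolution for small $b>0$. Comparison gives $y_\pm\ge-Ce^{-b(t-s)}E^\flat$ for $t\ge s$, with $C$ independent of $s$. Let $s\to-\infty$ and then $\varepsilon\to0$. This gives $|w_i|\le C_0E_i^\flat$ for $\ell\ge L$, so $h$ is bounded. By interior estimates, $|\nabla h|\le C\min(1,e^\ell)$.

**Step 2: an entropy inequality.** Since $\mathcal LE=0$, any vector function $f$ satisfies
$$\big(\mathcal L(E_jf_j)_j\big)_i=E_i\big(\partial_tf_i-A_i:\nabla^2f_i-\tilde b_i\cdot\nabla f_i\big)-\sum_{j\ne i}l_{ij}E_j(f_j-f_i),$$
where $\tilde b_i=b_i+2A_i\nabla\log E_i$. Apply this to $f=h$ and to $f_j=|h_j|^p$. Convexity gives
$$\big(\mathcal L(E_j|h_j|^p)_j\big)_i\le-cE_i\big|\nabla|h_i|^{p/2}\big|^2-p|h_i|^{p-2}h_i\big(\mathcal N_i(U)-\mathcal N_i(\tilde U)\big).\tag{21}$$

Fix any point $(t_0,x_0)$, with moving coordinate $X_0$. For large $R$, put $(t_1,x_1)=(t_0+R,x_0+Rv)$. For $r\le t_0$, write $\tau=t_1-r$ and define
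$$\chi_j(r,y)=\frac{G_{1j}(t_1,x_1;r,y)E_j(r,y)}{E_1(t_1,x_1)}=\varphi_j\psi_j\big[\Gamma_\tau(X_0-Y)+O(\tau^{-1/2}\beta_\tau(X_0-Y))\big].\tag{22}$$
These weights have total mass $\sum_j\int\chi_j\,dy=1$. Set
$$H(r)=\sum_j\int\chi_j|h_j|^p\,dy,\qquad\mathcal D(r)=\sum_j\int\chi_j\big|\nabla|h_j|^{p/2}\big|^2dy.$$
Integrating (21) against the adjoint solution $(\chi_j/E_j)_j$ yields
$$H(t_0)+c\int_s^{t_0}\mathcal D\,dr\le H(s)-p\int_s^{t_0}\!\!\int\mathcal S\,dy\,dr,$$
where
$$\mathcal S=\sum_j\chi_jE_j^{-1}|h_j|^{p-2}h_j\big(\mathcal N_j(U)-\mathcal N_j(\tilde U)\big).$$

Suppose $|X_0-Y|\le\delta_1\tau$, with $\delta_1$ small and $R$ large. By (5), $G_{1j}$ is a positive factor independent of $j$ times $\rho_j\psi_j$, with $|\rho_j-1|\le\varepsilon_0$. So (A$_\nu$) gives $\mathcal S\ge0$ in this region.

Elsewhere $|\mathcal S|\le C\beta_\tau(X_0-Y)$, since $h$ is bounded and $\mathcal N$ is locally Lipschitz. The integral of this bound over $\tau\ge R$, $|X_0-Y|\ge\delta_1\tau$ is at most $Ce^{-c\sqrt R}$. Thus
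$$H(t_0)+c\int_s^{t_0}\mathcal D\,dr\le H(s)+Ce^{-c\sqrt R}.\tag{23}$$

**Step 3: the entropy vanishes in the remote past.** Since $H$ is bounded, (23) shows that $\mathcal D$ is integrable. Choose $s_n\to-\infty$ with $\tau_n\mathcal D(s_n)\to0$, where $\tau_n=t_1-s_n$.

Fix $M$ and consider, at time $s_n$, the ball $|Y-X_0|\le M\sqrt{\tau_n}$. By (22), each $\chi_j$ is comparable to $\tau_n^{-d/2}$ on it. By Poincaré's inequality, the variance of $|h_j|^{p/2}$ on this ball is at most $C_M\tau_n\mathcal D(s_n)\to0$.

On a fixed proportion of the ball we have $\ell\le-c\sqrt{\tau_n}$, and there $h\to0$ uniformly. Hence the mean of $|h_j|^p$ over the whole ball tends to $0$. The exterior contributes at most $Ce^{-M/2}$ to $H(s_n)$. Since $M$ is arbitrary, $H(s_n)\to0$.

Now (23) gives $H(t_0)\le Ce^{-c\sqrt R}$. By (22), $\chi_j(t_0,y)\ge cR^{-d/2}$ for $|y-x_0|<1$. Therefore
$$\int_{|y-x_0|<1}|h(t_0,y)|^p\,dy\le CR^{d/2}e^{-c\sqrt R}.$$
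Letting $R\to\infty$ proves that $h=0$. ∎

## 6. Convergence

### Proof of Theorem 2

**Limits of $u$.** Fix $\nu\in S$. Consider lattice points $(t_n,x_n)\in\mathbb Z^{1+d}$ with
$$t_n\to\infty,\qquad\nu(t_n,x_n)\to\nu,\qquad z(t_n,x_n)\to\zeta\in\mathbb R.\tag{24}$$
By (6), $z(t+t_n,x+x_n)\to\ell_\nu(t,x)+\zeta$ locally uniformly. By parabolic estimates and Theorem 1, every subsequential limit of $u(\cdot+t_n,\cdot+x_n)$ is a critical front with amplitude $B=a(\nu)e^{-\zeta}$. By Lemma 11 there is only one such front, which we call $U_{\nu,B}$.

**Every $B>0$ occurs.** The set of $\zeta$ attainable in (24) is closed and invariant under the nontrivial group $\Lambda=\ell_\nu(\mathbb Z^{1+d})$. Take $t_n=n$ and lattice points
$$x_n=nv-\kappa(\log n)\,\xi/|\xi|^2+O(1).$$
By (14), $z(n,x_n)=\ell_\nu(n,x_n)+\kappa\log n+o(1)$, and this sequence is bounded. So some $\zeta$ is attainable. If $\Lambda$ is dense, all are. If $\Lambda$ is discrete, all are again, because $\kappa\log n$ accumulates at every point of $\mathbb R/\Lambda$.

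**The profile.** For lattice points $(\bar t,\bar x)$, uniqueness gives
$$U_{\nu,B}(t+\bar t,x+\bar x)=U_{\nu,Be^{-\ell_\nu(\bar t,\bar x)}}(t,x).\tag{25}$$
Define $\mathcal U_\nu(s,t,x)=U_{\nu,B}(t,x)$ with $B=e^{\ell_\nu(t,x)-s}$. By (25) this is periodic in $(t,x)$, and $U_{\nu,B}=\mathcal U_\nu(\ell_\nu-\log B,t,x)$. Lemmas 10 and 11 now give (i).

The estimates of Theorem 1 pass to the limit. They show that $cP(s)\le\mathcal U_{\nu,i}\le CP(s)$ and that $\mathcal U_{\nu,i}\sim se^{-s}\varphi_{\xi_\nu,i}$ as $s\to+\infty$, uniformly in $(\nu,t,x)$. Compactness and uniqueness then show that $U_{\nu,B}$ depends continuously on $(\nu,B)$, locally uniformly in $(t,x)$. So $\mathcal U$ is continuous.

**Proof of (ii).** Both terms in (3) are uniformly small when $z$ is large. A failure of (3) would therefore occur along a sequence with bounded $z$. Pass to nearby lattice points and to a subsequence satisfying (24). After translation, both terms converge to $U_{\nu,a(\nu)e^{-\zeta}}$, a contradiction. ∎

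### Proof of Corollary 3

Here $\mathcal N$ is increasing, so (A$_\nu$) holds for all $\nu$. It remains to treat sequences with $z\to-\infty$. Along them, translates of $u$ and of the corresponding fronts converge, up to subsequences, to bounded entire solutions with positive infimum.

Any two such solutions $U,\tilde U$ coincide. Otherwise we may assume $\theta=\sup U/\tilde U>1$. After translating and passing to a limit, the supremum is attained. At that point,
$$0\ge\mathcal L(\theta\tilde U-U)=(g(U)-g(\tilde U))U>0,$$
which is impossible. ∎

### Proof of Corollary 4

Rescale so that the period is one; this preserves (a)–(c). For (1), with $w=U-\tilde U$ and $\bar U=(U+\tilde U)/2$,
$$\mathcal N_1(U)-\mathcal N_1(\tilde U)=\gamma_1\big[\bar U_1(2w_1+w_2)+\bar U_2w_1\big],$$
and symmetrically for $\mathcal N_2$. Put $\Theta_i=\rho_i\gamma_i\psi_i\varphi_i^{1-p}$. The coefficient of $\bar U_1$ in (A$_\nu$) is
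$$\Theta_1\big(2|w_1|^p+|w_1|^{p-2}w_1w_2\big)+\Theta_2|w_2|^p\ge(\Theta_2-\Theta_1/K_p)|w_2|^p,$$
where
$$K_p=\Big(\max_{y\ge0}(y^{p-1}-2y^p)\Big)^{-1}=p\Big(\frac{2p}{p-1}\Big)^{p-1}.$$
The coefficient of $\bar U_2$ is treated in the same way. Let $\varrho=\varphi_1/\varphi_2$. Then (A$_\nu$) holds if, for some $p\ge2$,
$$K_p^{-1}<\frac{\gamma_1\psi_1}{\gamma_2\psi_2}\,\varrho^{1-p}<K_p\qquad\text{everywhere}.\tag{26}$$

For any $\xi$, the eigenvalue equations give
$$\varrho_{xx}+2(\partial_x\log\varphi_2-\xi)\varrho_x+(r_1-r_2)\varrho+\mu(1-\varrho^2)=0.$$
Evaluating at the extrema of $\varrho$, we find
$$\min\frac{r_1-r_2}\mu\le\varrho-\frac1\varrho\le\max\frac{r_1-r_2}\mu.$$

In case (a), $\frac12\le\varrho\le2$. Since $K_p\ge p2^{p-1}$, (26) holds for large $p$.

In cases (b) and (c), $\varrho$ is a constant independent of $\xi$. The linearized elliptic operator is self-adjoint, so $\psi_\xi$ is a multiple of $\varphi_{-\xi}$, and $\psi_1/\psi_2=\varrho$. The middle term of (26) is then $(\gamma_1/\gamma_2)\varrho^{2-p}$.

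In case (b), take $p=2$, for which $K_2=8$. In case (c), $r_1=r_2$ is covered by (a). Otherwise we may assume $r_1>r_2$, so that $\varrho>1$ and $\gamma_1\ge\gamma_2$. Choose $p\ge2$ with $\varrho^{p-2}=\gamma_1/\gamma_2$.

The coefficients do not depend on time, so (25) holds for all real $\bar t$ and the profile does not depend on $t$. By self-adjointness $k$ is even, so $c^*>0$ and shifts of the profile are time translations. Finally, $z\ge\ell+\frac32\log t$ by convexity, and the difference is $o(1)$ when $\ell=O(\log t)$. Theorem 2 gives the result. ∎

## 7. Proof of Proposition 5

Index the components by $j\in\mathbb Z/3\mathbb Z$, and put $\rho=\sum_ju_j$ and $w=\sum_je^{2\pi\mathrm ij/3}u_j$. Then $|u_j-\rho/3|\le\frac23|w|$.

Let $\varepsilon=10^{-3}$. Choose a smooth $b(\rho,|w|^2)\in[0,6]$ that is supported in $\{\rho\ge\frac14,\ |w|\le\varepsilon\}$ and equals $6$ on $\{\rho\ge\frac12,\ |w|\le\varepsilon/2\}$. Consider
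$$\partial_tu_j=\partial_{xx}u_j+u_{j-1}-\rho u_j+b\,(u_j-\rho/3).$$
On the support of $b$ we have $u_j\ge\frac1{13}$, so $g_j=\rho-b(u_j-\rho/3)/u_j$ is smooth and nonnegative. With $W=e^{-\mathrm i\sqrt3t/2}w$, the system becomes
$$\rho_t=\rho_{xx}+\rho-\rho^2,\qquad W_t=W_{xx}+\big(b-\tfrac12-\rho\big)W.$$
In particular (H1)–(H3) hold, with $k(\xi)=\xi^2+1$.

Take a compactly supported datum in which only the component $j=0$ is nonzero, with values in $[0,1]$. Then $\rho\le1$, and $W$ is real and positive for $t>0$. By Corollary 3 applied to $\rho$, there is $L$ such that, with $x(t)=2t-\frac32\log t-L$, we have $\rho\ge\frac12$ on $|x-x(t)|\le\pi/2$ for large $t$.

On this interval, $\underline W=\eta\cos^2(x-x(t))$ satisfies $\underline W_t-\underline W_{xx}\le4\underline W$, because $|\dot x|\le2$. Choose $\eta\le\varepsilon/2$ so that $\underline W<W$ at some large initial time. At a first contact point we would have $W_t-W_{xx}\ge\frac92W$, a contradiction. Hence $W(t,x(t))\ge\eta$ for all large $t$.

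The argument of $w(t,\cdot)$ is $\sqrt3\,t/2$, so
$$|w(t+1,x(t)+2)-w(t,x(t))|\ge\eta\sin(\sqrt3/2).$$
If (3) held with a continuous periodic profile, this difference would tend to $0$. ∎
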